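\documentclass[reqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ii}{\mathbf{i}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Conj}{Conj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\def\a{\alpha}
\def\e{\varepsilon}

\title{\textsc{\textbf{Almost every smooth cocycle in $\T\times SU(2)$ over a Diophantine rotation is reducible}}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, over any Diophantine rotation of the circle, almost every $C^\infty$ cocycle in $SU(2)$ is $C^\infty$ reducible. No closeness to constants is assumed, and the arithmetic condition is optimal. The proof has two parts. The first, valid for any number of frequencies, extends Krikorian's full measure reducibility theorem from analytic to $C^\infty$ cocycles. The second classifies smooth one-frequency cocycles over \emph{every} irrational rotation: each is almost reducible or smoothly conjugate to a diagonal cocycle. In particular, reducible cocycles are $C^\infty$ dense for every irrational frequency. Renormalization is not used.
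\end{abstract}

\tableofcontents

\section{Introduction and statement of the results}

This article takes up a question left open by N. Karaliolios in \cite{Ka18}. That paper, building on the work of H. Eliasson \cite{El02} and R. Krikorian \cite{Kr99a,Kr01}, describes smooth cocycles in $\T^d\times G$, $G=SU(2)$, from the topological point of view. Close to constants, the generic cocycle is not reducible. The paper records as open the metric counterpart: are reducible cocycles of full measure in the $C^\infty$ category?

We answer this question positively. For one frequency, the answer holds in the whole space of cocycles. Throughout, \emph{reducible} means $C^\infty$ conjugate to a constant.

\begin{thm}\label{thm main}
Let $\a\in\T$ be irrational.
\begin{enumerate}
\item If $\a$ is Diophantine, then $(\a,A)$ is reducible for almost every $A\in C^\infty(\T,G)$.
\item If $\a$ is Liouvillean, then the reducible cocycles over $\a$ form a shy set.
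\end{enumerate}
\end{thm}

``Almost every'' is made precise in definition \ref{def ae}, and it implies prevalence in the sense of \cite{HSY}. For example, let $Q$ be a quaternion-valued Fourier series with any smooth mean and independent Gaussian coefficients of positive, rapidly decreasing variances. Then $Q/|Q|$ is almost surely reducible, and so has pure point spectrum.

The local part of the proof holds for any number of frequencies.

\begin{thm}\label{thm local}
Let $\a\in\T^d$ be Diophantine. There exists $s_0$ with the following property. Let $I\subset\R$ be a compact interval, $\Omega\subset\C$ a connected open neighborhood of $I$, and $\lambda\mapsto C_\lambda\in SL(2,\C)$ a holomorphic map on $\Omega$ with non-constant trace. Then there is $\e>0$ such that, if
$\lambda\mapsto A_\lambda\in C^\infty(\T^d,SL(2,\C))$ is holomorphic on $\Omega$, is $G$-valued for $\lambda\in I$, and satisfies
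\[
\sup_{\lambda\in\Omega}\|A_\lambda-C_\lambda\|_{s_0}<\e,
\]
then $(\a,A_\lambda)$ is reducible for Lebesgue-almost every $\lambda\in I$.
\end{thm}

\begin{cor}\label{cor local}
Let $\a\in\T^d$ be Diophantine.
\begin{enumerate}
\item If $F\in C^\infty(\T^d,su(2))$ and $\|F\|_{s_0}$ is small enough, then $(\a,Ce^{F})$ is reducible for Haar-almost every $C\in G$.
\item The cocycles that are almost reducible but not reducible form a negligible set.
\end{enumerate}
\end{cor}

For cocycles that are analytic in $x\in\T^d$, full measure reducibility is due to Krikorian \cite{Kr99a,Kr99b}, who treats all compact semisimple groups. In the smooth category he obtains positive measure \cite{Kr99a}. The full measure results for $SL(2,\R)$, such as \cite{El92,CG}, rest on the fibered rotation number, which is not available here.

The global part of the proof is a classification by the \emph{degree} $r\geq0$, the rate of linear growth of the derivatives of the iterates. It needs no arithmetic condition.

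\begin{thm}\label{thm class}
Let $\a\in\T$ be irrational and let $A\in C^\infty(\T,G)$ have degree $r$.
\begin{enumerate}
\item If $r=0$, the cocycle is almost reducible. More precisely, to every continued fraction denominator $q$ of $\a$ correspond $B_q\in C^\infty(\T,G)$ and $C_q\in G$ such that, for every $s$,
\[
\|B_q\|_s=O(q^s),\qquad \|\Conj_{B_q}A-C_q\|_s=O(q^{-\infty}).
\]
\item If $r>0$, then $r$ is an integer and the cocycle is $C^\infty$ conjugate to
\[
\mathrm{diag}\big(e^{i(2\pi rx+\varphi(x))},e^{-i(2\pi rx+\varphi(x))}\big)
\]
for some $\varphi\in C^\infty(\T,\R)$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor dense}
For every irrational $\a\in\T$, reducible cocycles are dense in $C^\infty(\T,G)$. Moreover, every smooth cocycle over $\a$ is rigid or has a non-constant smooth invariant function.
\end{cor}

Global density and the classification were known for recurrent Diophantine $\a$, by the work of Krikorian \cite{Kr01}, K. Fr\k{a}czek \cite{Fr00,Fr04} and Karaliolios \cite{Ka16}. These works also introduce the degree and establish its quantization. They use renormalization, which changes the frequency, and a recurrence condition is still present in \cite{Ka26}. For \emph{analytic} cocycles in $SO(3)$, X. Hou, Y. Pan and Q. Zhou \cite{HPZ} prove almost reducibility in degree zero for all irrational $\a$. In positive degree they assume the recurrent Diophantine condition and ask about its removal. Theorem \ref{thm class} also shows that the local dichotomy of \cite{Ka18} applies to every cocycle of degree zero over every Diophantine rotation of the circle.

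The three main arguments are independent of each other.

In degree zero, $q$ iterates spread a function over only $o(q)$ Fourier modes. A dimension count turns this into barriers in frequency space, and an approximate eigenfunction is trapped between two barriers. The use of barriers is reminiscent of \cite{SS}. Building a conjugation from an approximate eigenfunction is the duality idea of A. Avila and S. Jitomirskaya \cite{AJ}.

In positive degree there is a measurable invariant section \cite{Fr00}. We prove that it is smooth by showing that its high frequency part would be transported to infinity. The same transport underlies the commutator method of \cite{TdA}, and the iteration over scales follows the pattern of regularity proofs for harmonic maps.

For theorem \ref{thm local}, we use Eliasson's reduction of resonances \cite{El92}, but we do not propagate a transversality condition. We shrink a complex disc around the parameter by a stopping rule and control its radius with the three circles theorem. This shows that the non-reducible parameters have no density point.

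We do not treat other compact groups, the global problem for $d\geq2$, or families that are only smooth in $\lambda$. Results for $SL(2,\R)$ without arithmetic conditions can be found in \cite{AFK,HY,AK,AF}.

\section{Notation and definitions}

The letter $K$ denotes constants that may change from line to line. A quantity is $O(t^{-\infty})$ if it is $O(t^{-s})$ for every $s$.

\subsection{The group $SU(2)$}

Let $\HH\subset M_2(\C)$ be the real span of $G$, that is, the quaternions. The operator norm $|\cdot|$ is Euclidean on $\HH$, with $|Q|^2=\det Q$, and $G$ is the unit sphere. The scalar product on $\g=su(2)\subset\HH$ is written $\langle\cdot,\cdot\rangle$ and is extended bilinearly to $\g_\C$.

Put $\ii=\mathrm{diag}(i,-i)$. The upper right entry identifies $\ii^\perp\subset\g$ with $\C$, and $\Ad(e^{\theta\ii})$ acts there as multiplication by $e^{2i\theta}$. For a unit vector $v\in\g$, the eigenvalues of $\mathrm{ad}\,v$ are $0$ and $\pm2i$.

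\subsection{Functional spaces}

We write $\|\cdot\|_s$ for the $C^s$ norm, and $\|\cdot\|$ for the $L^2$ norm or the norm of an operator on a Hilbert space. The projection on the Fourier modes in a set $J$ is $\Pi_J$. In section \ref{sec local} we use the norms
\[
|F|_s=\sum_k(1+|k|)^s|\hat F(k)|\leq K_s\|F\|_{s+d+1}.
\]
The norm $|\cdot|_0$ is submultiplicative, and $|FH|_s\leq K_s(|F|_s|H|_0+|F|_0|H|_s)$. If $|Y|_0\leq1/2$, then $|(1+Y)^{-1}|_s\leq K_s(1+|Y|_s)$.

\subsection{Arithmetics}

Let $|||\cdot|||$ be the distance to $\Z$, and put $e_k=e^{2\pi ik\cdot\a}$. The vector $\a$ is \emph{Diophantine} if $|||k\cdot\a|||\geq\gamma^{-1}|k|^{-\tau}$ for some $\gamma,\tau$ and all $k\neq0$. The other irrational numbers are \emph{Liouvillean}.

For $d=1$, the letter $q$ always denotes a continued fraction denominator of $\a$. Recall that
\begin{equation}\label{sep}
|||k\a|||>\frac1{2q}\qquad\text{for }0<|k|<q.
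\end{equation}

\subsection{Cocycles in $\T^d\times SU(2)$}

\subsubsection{Conjugation and reducibility}

The cocycle $(\a,A)$ is the map $(x,S)\mapsto(x+\a,A(x)S)$, and its iterates are $(n\a,A_n)$, $n\in\Z$. It is \emph{rigid} if a sequence of iterates with $n\to\infty$ converges uniformly to the identity. We set
\[
\Conj_BA=B(\cdot+\a)AB^{-1}.
\]
The cocycle is \emph{reducible} if $\Conj_BA$ is constant for some $B\in C^\infty(\T^d,G)$. It is \emph{almost reducible} if a sequence of such conjugates converges to a constant in $C^\infty$.

\subsubsection{The degree}

Let $d=1$. Define a unitary operator on $L^2(\T,\g_\C)$ by
\[
\UU v=\Ad(A)^{-1}v(\cdot+\a).
\]
Put $a_n=A_n^{-1}A_n'$ and $a=a_1$. Then $a_{n+m}=a_n+\UU^na_m$, so that for $n,m\geq1$
\begin{equation}\label{blocks}
a_n=\sum_{j=0}^{n-1}\UU^ja=\sum_{j=0}^{n-1}\UU^j\frac{a_m}m+O(m)
\end{equation}
uniformly on $\T$. By the mean ergodic theorem, $a_n/n$ converges in $L^2$ to the projection $D$ of $a$ on the $\UU$-invariant vectors. The function $|D|$ is invariant under the rotation, hence constant. The \emph{degree} is $r=|D|/2\pi$.

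Since $2\pi r=\inf_n\|a_n/n\|$, the degree is upper semicontinuous. Conjugation by $B$ replaces $\UU$ by $\Ad(B)\,\UU\Ad(B)^{-1}$, and $a$ by
\begin{equation}\label{gauge}
\Ad(B)(a+\UU\omega-\omega),\qquad\omega=B^{-1}B'.
\end{equation}
It therefore replaces $D$ by $\Ad(B)D$ and preserves $r$. When $r>0$ we set $u=D/|D|$, so that
\begin{equation}\label{def u}
|u|=1,\qquad\UU u=u,\qquad\int\langle a,u\rangle=2\pi r.
\end{equation}

\subsubsection{Negligible sets}

\begin{defn}\label{def ae}
A \emph{random series} is a sum $Q=Q_0+\sum_{j\geq1}t_jV_j$, almost surely convergent in $C^\infty(\T^d,\HH)$, where $Q_0$ is arbitrary, the $V_j$ span a dense subspace, and the $t_j$ are independent real random variables with absolutely continuous laws.

A set $\mathcal S$ of cocycles is \emph{negligible} if, for every random series, the event ``$Q$ has no zero and $Q/|Q|\in\mathcal S$'' has probability zero. A property holds for \emph{almost every} cocycle if it holds outside a negligible set. The set $\mathcal S$ is \emph{shy} if this event has probability zero for some choice of $\sum t_jV_j$ with compactly supported law and for all $Q_0$.
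\end{defn}

For $d\leq3$, a dimension count shows that $Q$ almost surely has no zero. The sets considered below are obtained from Borel subsets of Polish spaces by one projection, complements and countable unions. They are thus universally measurable.

\begin{lem}\label{lem fubini}
Let $\Sigma\subset C^\infty(\T^d,\HH)$ be universally measurable, and let $\Gamma(\lambda)=\sum_{j\leq m}\Gamma_j(\lambda)V_j$ with $\Gamma_j$ continuous on a non-trivial interval $J$. Suppose that, for every $Q$, we have $Q+\Gamma(\lambda)\notin\Sigma$ for almost every $\lambda\in J$. Then the random series lies in $\Sigma$ with probability zero.
\end{lem}

\begin{proof}
Fix the $t_j$ with $j>m$, and let $S\subset\R^m$ be the corresponding section of $\Sigma$. By Fubini's theorem, $|J||S|=\int_{\R^m}\int_J1_S\big(t+(\Gamma_j(\lambda))_j\big)\,d\lambda\,dt=0$.
\end{proof}

\section{Proof of almost reducibility}

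We prove item 1 of theorem \ref{thm class}. Assume $r=0$, fix $\eta=10^{-3}$, and let $q$ be large. On $L^2(\T,\C^2)$ consider the unitary operator
\[
U\psi=A^{-1}\psi(\cdot+\a),\qquad U^j\psi=A_j^*\,\psi(\cdot+j\a).
\]

\begin{lem}\label{lem band}
Uniformly in $0\leq j\leq q$, the map $A_j$ is $O(q^{-\infty})$-close in $C^0$ to a trigonometric polynomial of degree at most $\eta q$.
\end{lem}

\begin{proof}
By \eqref{blocks} and unique ergodicity, $\limsup\|a_n\|_0/n\leq\|a_m/m\|$ for every $m$. Hence $\|A_n'\|_0=o(n)$, and we can fix $m$ with $\|A_m'\|_0\leq\eta m/2$.

Write $A_j$ as a product of at most $q/m$ translates of $A_m$ and one translate of some $A_l$, $l<m$. Replace each factor by its Fourier truncation at order $\sqrt q$. The product changes by $O(q^{-\infty})$.

On the strip $|\mathrm{Im}\,x|\leq y=q^{-3/4}$, the truncations have uniformly bounded second derivatives. By Taylor's formula, the truncation of $A_m$ has norm at most $1+\eta my/2+O(y^2)\leq e^{\eta my}$ there. The new product is thus bounded by $2e^{\eta qy}$ on the strip, and its $k$-th Fourier coefficient is at most $2e^{\eta qy-2\pi|k|y}$. The sum of these bounds over $|k|>\eta q$ is $O(q^{-\infty})$.
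\end{proof}

Let $E$ be the range of $\Pi_{[-\eta q,\eta q]}$. For $|z|=1$, let $P_z$ be the spectral projection of $U$ for the arc $I_z=\{w:|w|=1,\ |w-z|\leq1/4q\}$.

\begin{lem}\label{lem barrier}
There is a trigonometric polynomial $f\geq0$ on the unit circle, of degree less than $q$ and mean at most $9\eta$, such that $\|P_z|_E\|=O(q^{-\infty})$ uniformly on the set $\{f(z)\leq1/2\}$.
\end{lem}

\begin{proof}
Define $W:E^q\to L^2$ by $W(c_0,\dots,c_{q-1})=\sum U^jc_j$, and let $W'=\Pi_{[-2\eta q,2\eta q]}W$. By lemma \ref{lem band}, $\|W-W'\|=O(q^{-\infty})$. Let $R$ be the orthogonal projection on $(\ker W')^\perp$. Then
\[
\tr R\leq2(4\eta q+1)\leq9\eta q,\qquad\|W(1-R)\|=O(q^{-\infty}).
\]
Consider the isometries $\phi_z:E\to E^q$, $\phi_zc=q^{-1/2}(z^{-j}c)_{0\leq j<q}$, and put $f(z)=\tr(\phi_z^*R\phi_z)$. The mean of $\phi_z\phi_z^*$ over the circle is $q^{-1}\mathrm{Id}$, so the mean of $f$ is at most $9\eta$.

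Suppose that $f(z)\leq1/2$. The operator $M(w)=\phi_w^*(1-R)\phi_z$ on $E$ is a polynomial in $w$ of degree less than $q$. It has norm at most $1$ on the circle, and $M(z)\geq1/2$. By Bernstein's inequality $\|M(w)-M(z)\|\leq1/4$ on $I_z$, so $\|M(w)^{-1}\|\leq4$ there.

In an orthonormal basis $(v_i)$ of $E$ we have, for every $l$,
\[
\sum_iM_{il}(U)v_i=q^{-1/2}W(1-R)\phi_zv_l=O(q^{-\infty}).
\]
Apply to this vector the operator $\big(1_{I_z}(M^{-1})_{lp}\big)(U)$, whose norm is at most $4$, and sum over $l$. The left side becomes $P_zv_p$. Since $\dim E\leq q$, the lemma follows.
\end{proof}

\textbf{Two barriers.} Fix any $z$. By \eqref{sep}, the points $ze_{-k}$ with $|k|\leq q/5$ are $1/2q$-separated, the circle having length $1$. As in \cite{Ga}, bound the value of $f$ at each of them by its mean plus its variation on an arc of length $1/2q$. Bernstein's inequality in $L^1$ gives
\[
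\sum_{|k|\leq q/5}f(ze_{-k})\leq2q\int f+\int|f'|\leq(2+2\pi)q\int f\leq75\eta q.
\]
So $f(ze_{-k})>1/2$ for at most $0.15\,q$ of these $k$. Choose $k_-\in[-q/5,0]$ and $k_+\in[0,q/5]$ with $f(ze_{-k_\pm})\leq1/2$.

Since $U(e^{2\pi ikx}\psi)=e_ke^{2\pi ikx}U\psi$, we have $P_z(e^{2\pi ikx}\psi)=e^{2\pi ikx}P_{ze_{-k}}\psi$. Lemma \ref{lem barrier} therefore gives $\|\Pi_JP_z\|=O(q^{-\infty})$, where $J$ is the set of modes within $\eta q$ of $k_-$ or $k_+$.

Let $\Pi=\Pi_{[k_-,k_+]}$. Truncating $A^{-1}$ at order $\eta q/2$ shows that $[U,\Pi](1-\Pi_J)=O(q^{-\infty})$. Hence
\begin{equation}\label{comm}
\|[U,\Pi]P_z\|\leq\e_q,
\end{equation}
where $0<\e_q=O(q^{-\infty})$ does not depend on $z$.

\textbf{An approximate eigenfunction.} Let $v\in\C^2$ be a unit vector, seen as a constant function. The circle is covered by $14q$ arcs $I_z$, so $\|P_zv\|^2\geq1/14q$ for some $z$. Put $\psi_0=P_zv/\|P_zv\|$, and take $\Pi$ as above for this $z$. Since $\Pi v=v$,
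\[
\|\Pi\psi_0\|\geq|(\psi_0,v)|\geq(14q)^{-1/2}.
\]
Let $L=\lfloor\e_q^{-1/2}\rfloor$. By \eqref{comm}, $\|\Pi U^j\psi_0\|\geq\|\Pi\psi_0\|-j\e_q\geq(16q)^{-1/2}$ for $0\leq j<L$. By Parseval's identity there is $\zeta$, $|\zeta|=1$, such that
\[
\psi_1=\Pi\sum_{j=0}^{L-1}\zeta^{-j}U^j\psi_0\qquad\text{satisfies}\qquad\|\psi_1\|^2\geq\frac L{16q}.
\]
Telescoping and \eqref{comm} give $\|(U-\zeta)\psi_1\|\leq2+L\e_q\leq3$. Thus $\psi=\psi_1/\|\psi_1\|$ is a trigonometric polynomial of degree at most $q/5$, with
\[
\|\psi\|=1,\qquad\|U\psi-\zeta\psi\|=O(q^{-\infty}).
\]
Each Sobolev norm of $U\psi-\zeta\psi$ is polynomially bounded in $q$. By interpolation, the last estimate holds in every $C^s$.

\textbf{The conjugation.} As $|U\psi|=|\psi(\cdot+\a)|$, we get $|\psi(\cdot+\a)|^2-|\psi|^2=O(q^{-\infty})$. The polynomial $|\psi|^2$ has mean $1$ and degree less than $q$. By \eqref{sep}, $|\psi|^2=1+O(q^{-\infty})$ in every $C^s$. Bernstein's inequality then gives $\|\psi\|_s=O(q^s)$.

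Let $B_q^{-1}$ be the $G$-valued map with first column $\psi/|\psi|$. The first column of $\Conj_{B_q}A$ is $(\zeta^{-1},0)+O(q^{-\infty})$ in every $C^s$, and it determines the second column. This proves item 1, with $C_q=\mathrm{diag}(\zeta^{-1},\zeta)$. \qed

\section{Proof of smooth diagonalization}

We prove item 2 of theorem \ref{thm class}. Assume $r>0$. Our goal is to show that the section $u$ of \eqref{def u} is smooth.

\subsection{Almost diagonal cocycles}

Every smooth map $n:\T\to\g$ with $|n|=1$ can be straightened. Solve $B_0'=\frac14B_0[n',n]$ with $\Ad(B_0(0))n(0)=\ii$. Then $\Ad(B_0)n\equiv\ii$, and $B=e^{\theta x\ii}B_0$ is periodic for some constant $\theta\in[0,2\pi)$. Thus
\begin{equation}\label{straight}
\Ad(B)n=\ii,\qquad\omega=B^{-1}B'=\tfrac14[n',n]+\theta n,\qquad\langle\omega,n\rangle\equiv\theta.
\end{equation}

\begin{lem}\label{lem identity}
Let $A=e^{\Phi\ii}e^\beta$ have degree $r>0$, where $\beta\perp\ii$, $\|\beta\|_0\leq1$ and $\Phi(x+1)=\Phi(x)+2\pi r$. Put $f=|u-\ii|^2/2$ and $X=\|u-\ii\|$. Then, with an absolute constant $K$,
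\[
\Big|\int\Phi'f(\cdot+\a)\Big|\leq K\|\beta'\|(X+\|\beta\|),\qquad
\|f(\cdot+\a)-f\|_{L^1}\leq K\|\beta\|(X+\|\beta\|).
\]
\end{lem}

\begin{proof}
Let $p=\UU\ii=\Ad(e^{-\beta})\ii$. Then
\begin{equation}\label{a diag}
a=\Phi'p+\beta'+O(|\beta||\beta'|).
\end{equation}
We have $\langle u,\ii\rangle=1-f$ and, by invariance, $\langle u,p\rangle=1-f(\cdot+\a)$. Also $\langle u,\beta'\rangle=\langle u-\ii,\beta'\rangle$. Inserting \eqref{a diag} in $\int\langle a,u\rangle=2\pi r=\int\Phi'$ gives the first estimate. The second follows from
\[
f(\cdot+\a)-f=\langle u-\ii,\ii-p\rangle+\tfrac12|\ii-p|^2.\qedhere
\]
\end{proof}

\subsection{The invariant section at a given scale}

For $g\in C_c^\infty(\R)$, let $g_t$ be the Fourier multiplier $g(k/t)$, so that
\begin{equation}\label{mult}
g_tv(x)=\int_\R\hat g(\xi)\,v(x+\xi/t)\,d\xi.
\end{equation}
Fix a smooth even function $\chi$ with values in $[0,1]$, equal to $1$ on $[-1,1]$ and to $0$ outside $(-2,2)$. Set
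\[
w_t=\chi_tu,\qquad b_t=w_t-\UU w_t=[\chi_t,\UU]u,
\]
\[
\Theta(t)=\|\Pi_{|k|>t}u\|,\qquad\mathcal E(t)=\|\Pi_{t/2<|k|<8t}u\|.
\]
Clearly $\|w_t\|_0\leq K$ and $\|w_t'\|_0\leq Kt$. We also have
\begin{gather}
t\|b_t\|_0+\|b_t'\|_0\leq K,\label{b sup}\\
t\|b_t\|+\|b_t'\|\leq K\mathcal E(t)+O(t^{-\infty}),\qquad
\|\Pi_{|k|>3t}b_t\|=O(t^{-\infty}).\label{b L2}
\end{gather}
Indeed, let $R=\Ad(A)^{-1}$. Then \eqref{b sup} follows from
\[
b_t(x)=\int_\R t\hat\chi(t(y-x))\,(R(y)-R(x))\,u(y+\a)\,dy.
\]
For \eqref{b L2}, write $\hat b_t(k)=\sum_l(\chi(k/t)-\chi(l/t))\hat R(k-l)e_l\hat u(l)$. The non-zero terms with $|k-l|\geq t/2$ have $|k|\leq5|k-l|$, and contribute $O(t^{-\infty})$ in $H^1$. The other non-zero terms have $t/2<|l|<3t$ and $|k|<3t$. Their first factor is at most $K|k-l|/t$, and Young's inequality applies.

The next lemma converts $L^2$ bounds into uniform ones.

\begin{lem}\label{lem spread}
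Let $0\leq f\leq K$ be $K\sigma$-Lipschitz on $\T$, with $|f(\cdot+\a)-f|\leq K/\sigma$. Then $\|f\|_0^4\leq K'\max(\sigma/q,q/\sigma)\|f\|^2$, where $K'$ depends only on $K$.
\end{lem}

\begin{proof}
Let $m=f(x_0)$ be the maximum. For some $c=c(K)>0$, we have $f\geq m/2$ within distance $cm/\sigma$ of the points $x_0+j\a$, $0\leq j\leq cm\sigma$. By \eqref{sep}, the measure of this set is at least a constant times $\min(q,m\sigma)\min(1/q,m/\sigma)$. This is at least a constant times $m^2\min(\sigma/q,q/\sigma)$.
\end{proof}

Call a sequence of pairs $(q,t)$ \emph{tame} if $q\to\infty$, each ratio $t/q$ lies in $\{1,2,4,\dots\}$, and
\[
\sup_{q\leq\sigma\leq t}\frac\sigma q\,\Theta(\sigma)\longrightarrow0.
\]
If $(q,t)$ is tame, so is $(q,16t)$, because $\Theta$ is non-increasing. In lemmas \ref{lem flat} to \ref{lem coercive}, limits are taken along a tame sequence, and we write
\[
w=w_t,\qquad b=b_t,\qquad v=u-w.
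\]

\begin{lem}\label{lem flat}
The following hold uniformly on $\T$.
\begin{enumerate}
\item $|w|=1+o(1)$ and $w'=o(t)$. The mean of $|v|^2$ on any interval of length $1/t$ is $o(1)$.
\item For fixed $L$ and uniformly in $|j|\leq Lt$, we have $\UU^jw=w+o(1)$ and $a_j=2\pi rjw+o(t)$.
\end{enumerate}
\end{lem}

\begin{proof}
Apply lemma \ref{lem spread} to $|w_{2\sigma}-w_\sigma|$, whose $L^2$ norm is at most $\Theta(\sigma)$. For $\sigma=2^lq<t$, $l\geq0$, tameness gives the bound $2^{-l/4}o(1)$, uniformly in $l$. For $\sigma=2^{-l}q$ with $l$ fixed we get $o(1)$, since $\Theta(\sigma)\to0$. Summing,
\begin{equation}\label{coarse}
\|w-w_{2^{-l}q}\|_0=o(1)\qquad\text{for every fixed }l\geq0.
\end{equation}
By Bernstein's inequality, $\|w'\|_0\leq o(t)+K2^{-l}t$. As $l$ is arbitrary, $w'=o(t)$. Lemma \ref{lem spread} applied to $|1-|w_q||$ gives $|w|=1+o(1)$.

Take a Schwartz function $\phi\geq0$ of integral $1$, positive on $[0,1]$, with Fourier transform supported in $[-1,1]$. Then
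\[
\int\phi(\xi)u(x+\xi/t)\,d\xi=\int\phi(\xi)w(x+\xi/t)\,d\xi=w(x)+o(1).
\]
Since $|u|=1$, this gives $\int\phi(\xi)|u(x+\xi/t)-w(x)|^2d\xi=1-|w(x)|^2+o(1)=o(1)$. Item 1 follows.

The function $\UU^jw-w=v-\UU^jv$ is $O(t)$-Lipschitz, and its mean square on every interval of length $1/t$ is $o(1)$. It is therefore uniformly $o(1)$.

Finally, fix $l$ and let $\sigma=2^{-l}q$, $m=\lceil\sigma\rceil$. We have $\|a_m'\|_0\leq Km^2$ and $\|\UU a_m-a_m\|_0\leq K$. So lemma \ref{lem spread} applies to $|a_m/m-2\pi rw_\sigma|$, which tends to $0$ in $L^2$. With \eqref{coarse} we get $a_m/m=2\pi rw+o(1)$. By \eqref{blocks},
\[
a_j=2\pi rjw+o(t)+O(2^{-l}t)\qquad(0\leq j\leq Lt),
\]
and $l$ is arbitrary. For negative indices, use $a_{-j}=-\UU^{-j}a_j$.
\end{proof}

From now on $n=w/|w|$. The constraint $|u|=1$ controls the component of $v$ along $n$.

\begin{lem}\label{lem parallel}
For fixed $g\in C_c^\infty(\R)$, we have $\|g_t(1-|w|^2)-2\langle w,g_tv\rangle\|\leq o(1)\|v\|$.
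\end{lem}

\begin{proof}
We have $1-|w|^2=2\langle w,v\rangle+|v|^2$. By \eqref{mult}, the commutator of $g_t$ with multiplication by $w$ has norm $O(\|w'\|_0/t)=o(1)$. The function $g_t|v|^2$ is $O(\|v\|^2)$ in $L^1$, and uniformly $o(1)$ by lemma \ref{lem flat}. Its $L^2$ norm is thus $o(1)\|v\|$.
\end{proof}

\subsection{Decay of the Fourier coefficients}

We first show that a band of frequencies above $t$ carries only a small part of the tail of $u$.

\begin{lem}\label{lem transport}
For every fixed $s$, we have $\mathcal E(16t)=o\big(\Theta(t/2)+t^{-s}\big)$.
\end{lem}

\begin{proof}
Put $\Lambda=\Theta(t/2)+t^{-s}$. By \eqref{b L2}, $\|v\|+t\|b\|\leq K\Lambda$. Take $g\in C_c^\infty((4,\infty))$ with values in $[0,1]$ and equal to $1$ on $[8,128]$. Since $u$ is real and $g_tu=g_tv$, it suffices to prove that $\|g_tv\|=o(\Lambda)$.

Let $\pi_0(x)$ and $\pi_\pm(x)$ be the eigenprojections of $\mathrm{ad}\,n(x)$ for the eigenvalues $0$ and $\pm2i$. The polynomial $|w|^2$ has degree at most $4t$, so $g_t(1-|w|^2)=0$. Lemma \ref{lem parallel} gives $\|\pi_0g_tv\|=o(\Lambda)$.

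Fix $L$. Integrate $A_j'=A_ja_j$ using lemma \ref{lem flat}. For each $\xi$ we obtain, uniformly in $x$ and $|j|\leq Lt$,
\[
A_j(x+\xi/t)=A_j(x)\exp\Big(\frac{2\pi rj\xi}t\,n(x)\Big)+o(1).
\]
Let $G_j$ be the multiplier $g((k-2rj)/t)$. Inserting the last formula in \eqref{mult} and using dominated convergence, we find
\begin{equation}\label{egorov}
\pi_\pm g_t\,\UU^{\pm j}=\pi_\pm\UU^{\pm j}G_j+o(1)\qquad(0\leq j\leq Lt)
\end{equation}
in operator norm, uniformly in $j$.

Since $\UU v-v=b$, we have
\[
v=\UU^jv-\sum_{i=0}^{j-1}\UU^ib=\UU^{-j}v+\sum_{i=1}^j\UU^{-i}b.
\]
Apply $\pi_+g_t$ to the first expression and $\pi_-g_t$ to the second. For $i\geq0$ the multiplier $G_i$ is supported in $k>4t$, so $\|G_ib\|=O(t^{-\infty})$ by \eqref{b L2}. Hence \eqref{egorov} yields
\[
\|\pi_\pm g_tv\|\leq\|G_jv\|+o(\Lambda)\qquad(0\leq j\leq Lt).
\]
Let $m$ be any positive integer. As $r>0$, for $L$ large enough there are $m$ values of $j$ in this range whose multipliers $G_j$ have disjoint supports. For one of them, $\|G_jv\|\leq m^{-1/2}\|v\|$. Since $m$ is arbitrary, $\|\pi_\pm g_tv\|=o(\Lambda)$.
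\end{proof}

Conversely, one band controls the whole tail.

\begin{lem}\label{lem coercive}
We have $\Theta(2t)\leq K\mathcal E(t)+O(t^{-\infty})$.
\end{lem}

\begin{proof}
Straighten $n$ by the map $B$ of \eqref{straight}, for which $\omega=o(t)$. Put $\tilde A=\Conj_BA$ and $\tilde a=\tilde A^{-1}\tilde A'$. Then
\[
\Ad(\tilde A)^{-1}\ii=\Ad(B)\,\UU n=\ii-\Ad(B)(n-\UU n).
\]
Here $\UU n=(w-b)/|w-b|$, so $|n-\UU n|\leq K|b|$ and $|(n-\UU n)'|\leq K(|b'|+t|b|)$.

The map $\beta\mapsto\Ad(e^{-\beta})\ii$ is a local diffeomorphism at $0$ from $\ii^\perp$ to the unit sphere. We can therefore write $\tilde A=e^{\Phi\ii}e^\beta$, with
\[
\beta\perp\ii,\qquad|\beta|\leq K|b|,\qquad|\beta'|\leq K(|b'|+t|b|),
\]
and with $\Phi(x+1)=\Phi(x)+2\pi m$ for some $m\in\Z$.

By \eqref{b sup}, $|\beta||\beta'|=O(1/t)$. Take the scalar product of formula \eqref{a diag} for $\tilde a$ with $p=\Ad(B)\,\UU n$. Using \eqref{gauge}, and then the fact that $\langle\omega,n\rangle$ is constant, we get
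\begin{align*}
\Phi'&=\langle a+\UU\omega-\omega,\UU n\rangle+O(1/t)\\
&=\langle a,\UU n\rangle+\langle\omega,n-\UU n\rangle+O(1/t)=\langle a,n\rangle+o(1).
\end{align*}
In particular $\Phi'$ is bounded. As $\langle a,n\rangle(\cdot+j\a)=\langle\UU^ja,\UU^jn\rangle$, lemma \ref{lem flat} gives
\[
S:=\frac1t\sum_{j=0}^{t-1}\Phi'(\cdot+j\a)=\langle a_t/t,n\rangle+o(1)=2\pi r+o(1)
\]
uniformly. Integrating, we find $m=r+o(1)$. So $r$ is an integer and eventually $m=r$.

Apply lemma \ref{lem identity} to $\tilde A$, for which $X=\|u-n\|$ and $\int f=X^2/2$. Put $\kappa=t\|b\|+\|b'\|$. For $0\leq j<t$, the lemma bounds both
\[
\Big|\int\Phi'(\cdot+j\a)f(\cdot+(j+1)\a)\Big|\qquad\text{and}\qquad\|f(\cdot+(j+1)\a)-f\|_{L^1}
\]
by $K\kappa(X+\kappa)$. Averaging over $j$, we obtain $\int Sf\leq K\kappa(X+\kappa)$. Since $S\geq\pi r$ and $f\geq0$, this gives $X\leq K\kappa$.

Lemma \ref{lem parallel} with $g=\chi(\cdot/4)$ gives $\|1-|w|^2\|\leq K\mathcal E(t)+o(1)\|v\|$. Therefore
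\[
\|v\|\leq X+\|1-|w|\|\leq K\kappa+K\mathcal E(t)+o(1)\|v\|.
\]
We conclude by \eqref{b L2} and the inequality $\Theta(2t)\leq\|v\|$.
\end{proof}

Apply lemma \ref{lem coercive} to $(q,16t)$, and then lemma \ref{lem transport}. Along every tame sequence,
\begin{equation}\label{decay}
\Theta(32t)=o\big(\Theta(t/2)+t^{-s}\big).
\end{equation}

Fix $s\geq1$ and let $\e_q=\Theta(q)+q^{-s}$, which tends to $0$. We claim that, for some $q$,
\[
\Theta(64^iq)\leq64^{-si}\e_q\qquad\text{for all }i\geq0.
\]
Otherwise, for each $q$ let $i+1\geq1$ be the first index at which the inequality fails, and set $t=2\cdot64^iq$. For $q\leq\sigma\leq t$ we have $\Theta(\sigma)\leq64\e_qq/\sigma$, so the sequence $(q,t)$ is tame. Then \eqref{decay} gives $\Theta(64^{i+1}q)=o(64^{-si}\e_q)$, a contradiction.

Thus $\Theta(\sigma)=O(\sigma^{-s})$ for every $s$, and $u$ is smooth. Straightening $u$ by \eqref{straight} conjugates $A$ to a cocycle that commutes with $\ii$, that is, to some $e^{\Phi\ii}$. By \eqref{def u}, $\int\Phi'=2\pi r$. This proves item 2. \qed

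\section{Proof of full measure reducibility}\label{sec local}

We prove theorem \ref{thm local}. Conjugations are allowed to take values in $GL(2,\C)$ until the last paragraph of the proof.

\subsection{The parameters of the scheme}

We use the following classical fact. There is an absolute $\theta\in(0,1)$ such that, if $f$ is holomorphic and bounded by $1$ on $|\zeta|<3$, and $X\subset[-1,1]$ has measure at least $1$, then
\begin{equation}\label{two const}
\max_{|\zeta|\leq1}|f|\leq\big(\sup\nolimits_X|f|\big)^\theta.
\end{equation}
(The two constants theorem in the upper half-disc gives such a bound near $i$, and the three circles theorem propagates it.) Fix an integer $p\geq2/\theta$.

Choose an integer $\tau\geq d$ such that $|e_k-1|\geq N^{-\tau}$ for $0<|k|\leq2N$ and all large $N$. Set
\[
N_{n+1}=N_n^9,\qquad\delta_n=N_n^{-5\tau},\qquad\eta_n=\delta_n^{2p+3},\qquad\e_n=\eta_n^5=N_n^{-\nu},
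\]
where $\nu=25\tau(2p+3)$. Let $s_1=15\nu$ and $s_0=s_1+d+1$.

Fix $\rho_0>0$ such that the closed $\rho_0$-neighborhood of $I$ lies in $\Omega$, and $M\geq4$ such that $|C_\lambda|\leq M-1$ there. The number $N_0$ will be taken large. The constants $K$ do not depend on $N_0$ or on $n$.

For an invertible matrix $C$ whose eigenvalues have ratio $\kappa$, put
\[
h(C)=\frac{(\tr C)^2}{\det C}=2+\kappa+\kappa^{-1}.
\]
The resonant values of $h$ are $c_k=2+e_k+e_{-k}$. For a function on a disc centered at $\lambda_0$, write
\[
\osc(h,\rho)=\max_{|\lambda-\lambda_0|\leq\rho}|h(\lambda)-h(\lambda_0)|.
\]

Consider a matrix $C$ and a map $F\in C^\infty(\T^d,M_2(\C))$, both continuous in $\lambda$ on a closed disc and holomorphic inside. The pair $(C,F)$ is \emph{of level $n$} if, on the disc,
\[
|C|\leq M-2^{-n},\quad\big|\log|\det C|\big|\leq1-2^{-n},\quad|F|_0\leq\e_n,\quad|F|_{s_1}\leq N_n^{s_1/3}.
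\]

\subsection{The K.A.M. step}

\begin{lem}\label{lem step}
Let $(C,F)$ be of level $n$ on a disc $\Delta$, and let $h=h(C)$. Assume one of the following:
\begin{itemize}
\item[(NR)] $|h-c_k|\geq\eta_n$ on $\Delta$ for all $0<|k|\leq N_n$;
\item[(R)] $|h-c_k|\leq3\delta_n$ on $\Delta$ for some $0<|k|\leq N_n$.
\end{itemize}
Then $C+F$ is conjugate to $C_++F_+$, where $(C_+,F_+)$ is of level $n+1$ on $\Delta$. For $\rho$ up to the radius of $\Delta$, the function $h_+=h(C_+)$ satisfies
\begin{equation}\label{osc}
\osc(h_+,\rho)\geq K^{-1}\osc(h,\rho)^2-\eta_n^3.
\end{equation}
In case (NR), moreover:
\begin{enumerate}
\item the value of $(C_+,F_+)$ at $\lambda$ depends only on the value of $(C,F)$ at $\lambda$, and $|h_+-h|\leq K\e_n$;
\item the conjugation is $1+Y$, where $Y$ is a trigonometric polynomial of degree at most $N_n$ with $|Y|_0\leq3\eta_n^{-2}|F|_0$;
\item for every $s$ and $n\geq n(s)$, we have $|F_+|_s+N_n^s|F_+|_0\leq K_s|F|_s$.
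\end{enumerate}
\end{lem}

\begin{proof}
We drop the index $n$. In case (NR), put $(\tilde C,\tilde F)=(C,F)$ and $N'=N$.

\textbf{Reduction of the resonance.} In case (R), we use the identity $(\kappa-e_k)(\kappa-e_{-k})=\kappa(h-c_k)$ and the bound $|e_k-e_{-k}|\geq N^{-\tau}$. They show that the eigenvalues of $C$ can be labeled, uniquely and holomorphically, so that
\[
\mu_1/\mu_2=e_ke^z,\qquad|z|\leq K\delta N^\tau=KN^{-4\tau}.
\]
Then $|\mu_1-\mu_2|\geq K^{-1}N^{-\tau}$, so the eigenprojections $P_1,P_2$ are holomorphic and bounded by $KN^\tau$. The map $e^{-2\pi ik\cdot x}P_1+P_2$ conjugates $C+F$ to $\tilde C+\tilde F$, where
\[
\tilde C=\mu_2\big(1+(e^z-1)P_1\big),\qquad|\tilde F|_0\leq KN^{2\tau}\e\leq\eta^4,\qquad|\tilde F|_{s_1}\leq KN^{2\tau+s_1}.
\]
We have $|\det\tilde C|=|\det C|$ and $|\tilde C|\leq2$. Also $\tilde h=h(\tilde C)=2+2\cosh z=4+O(N^{-8\tau})$. Put $N'=N^2$. For $0<|l|\leq N'$ we have $|c_l-4|=|e_l-1|^2\geq N^{-4\tau}$, hence $|\tilde h-c_l|\geq\eta$.

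Let $z_0=z(\lambda_0)$ and $m=\osc(z,\rho)$, so that $m\geq K^{-1}\osc(h,\rho)$. On the disc of radius $\rho$, the function $|z-z_0|$ takes both values $m$ and $m/2$. One of them differs from $2|z_0|$ by at least $m/4$. At the corresponding point $|z+z_0|\geq m/4$, and so $|z^2-z_0^2|\geq m^2/8$. Consequently
\begin{equation}\label{osc tilde}
\osc(\tilde h,\rho)\geq K^{-1}\osc(h,\rho)^2.
\end{equation}
This also holds in case (NR), where $\tilde h=h$ is bounded.

\textbf{Elimination of the low modes.} We remove these modes by a fixed point argument, in the spirit of \cite{HY}. The operator $Y\mapsto e_lY\tilde C-\tilde CY$ on $M_2(\C)$ has determinant
\[
(\det\tilde C)^2\,e_l(e_l-1)^2(c_l-\tilde h).
\]
By Cramer's rule, its inverse has norm at most $KN^{4\tau}/\eta\leq\eta^{-2}$ for $0<|l|\leq N'$. We look for $Y$, with modes in this range, such that
\[
Y(\cdot+\a)\tilde C-\tilde CY=-\Pi_{0<|l|\leq N'}W+\hat W(0)Y,\qquad W=(1+Y(\cdot+\a))\tilde F.
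\]
Since $\eta^{-2}|\tilde F|_0\leq\eta^2$, the contraction principle gives a unique solution with $|Y|_0\leq1/2$. It is holomorphic in $\lambda$, and $|Y|_0\leq3\eta^{-2}|\tilde F|_0$. The equation says that $\Conj_{1+Y}(\tilde C+\tilde F)=C_++F_+$, with
\[
C_+=\tilde C+\hat W(0),\qquad F_+=(\Pi_{|l|>N'}W)(1+Y)^{-1}.
\]

The equation also gives $|Y|_s\leq2\eta^{-2}|W|_s$ and $|W|_s\leq K_s(|\tilde F|_s+|Y|_s|\tilde F|_0)$. If $4K_s\eta^2\leq1$, it follows that $|W|_s\leq2K_s|\tilde F|_s$. Then, with a new $K_s$,
\[
|F_+|_s+(N')^s|F_+|_0\leq K_s|\tilde F|_s.
\]
The condition on $\eta$ holds for $n\geq n(s)$, and for all $n$ if $s=s_1$. In both cases we obtain
\[
|F_+|_{s_1}\leq KN^{2\tau+s_1}\leq N_{n+1}^{s_1/3},\qquad|F_+|_0\leq KN^{-2s_1/3}=KN^{-10\nu}\leq\e_{n+1}.
\]
Finally, $|C_+-\tilde C|\leq2|\tilde F|_0$. This gives the bounds on $C_+$ and $|h_+-\tilde h|\leq K|\tilde F|_0$. Now \eqref{osc} follows from \eqref{osc tilde}.
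\end{proof}

\subsection{The stopping rule}

The function $h_0=h(C_\lambda)$ is non-constant. By compactness we can take $N_0$ so large that $\osc(h_0,\rho_0)>\delta_0$ for every center in $I$. We then take the $\e$ of the theorem so small that $(C_\lambda,A_\lambda-C_\lambda)$ is of level $0$ on all these discs.

Fix $\lambda_0$ in the interior of $I$. Suppose that we have a pair $(C_n,F_n)$ of level $n$ on the disc of radius $\rho_n$ about $\lambda_0$, and let $h_n=h(C_n)$. Define
\[
\rho_{n+1}=\max\{\rho\leq\rho_n:\osc(h_n,\rho)\leq\delta_n\}>0.
\]
On the disc of radius $\rho_{n+1}$, condition (R) holds if $|h_n(\lambda_0)-c_k|\leq2\delta_n$ for some $0<|k|\leq N_n$. Otherwise (NR) holds. So lemma \ref{lem step} produces the next pair.

\begin{lem}\label{lem radii}
The numbers $\ell_n=\log(\rho_n/\rho_{n+1})$ satisfy $\ell_{n+1}\geq2\ell_n>0$. In particular $\osc(h_n,\rho_{n+1})=\delta_n$ for all $n$.
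\end{lem}

\begin{proof}
We have $\ell_0>0$ by the choice of $N_0$. Suppose $\ell_n>0$. Then $\osc(h_n,\rho_{n+1})=\delta_n$, while $\osc(h_n,\rho_n)\leq K$. By the three circles theorem, $\log\osc(h_n,\rho)$ is convex in $\log\rho$. At $\rho=\rho_{n+1}e^{-2\ell_n}$ this gives
\[
\osc(h_n,\rho)\geq\delta_n^3/K^2\geq\delta_n^4.
\]
By \eqref{osc}, $\osc(h_{n+1},\rho)\geq K^{-1}\delta_n^8-\eta_n^3>\delta_n^9=\delta_{n+1}$. Hence $\rho_{n+2}<\rho$.
\end{proof}

\subsection{Absence of density points}

By lemma \ref{lem radii}, $\rho_n\to0$, and $\rho_n\geq4\rho_{n+1}$ for large $n$. Theorem \ref{thm local} therefore follows from the Lebesgue density theorem and the next lemma.

\begin{lem}
For all large $n$, the reducible parameters fill at least a quarter of $[\lambda_0-\rho_{n+1},\lambda_0+\rho_{n+1}]$.
\end{lem}

\begin{proof}
Use the variable $\zeta=(\lambda-\lambda_0)/\rho_{n+1}$. The function $h_n$ is bounded by $K$ on $|\zeta|\leq4$, and $\max_{|\zeta|\leq1}|h_n'|\geq\delta_n$. By \eqref{two const}, the set
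\[
\{\zeta\in[-1,1]:|h_n'(\zeta)|>\delta_n^p\}
\]
has measure at least $1$, since otherwise $\delta_n\leq K\delta_n^2$.

Divide $[-1,1]$ into intervals of length between $\delta_n^{p+1}$ and $2\delta_n^{p+1}$. Let $J$ be one that meets this set. As $h_n''$ is bounded,
\[
|h_n(\zeta)-h_n(\zeta')|\geq\tfrac12\delta_n^p|\zeta-\zeta'|\qquad\text{on }J.
\]
It suffices to show that at least half of $J$ is reducible.

We discard the levels above $n$ and continue by excluding resonances, as in \cite{DS}. Put $S_n=J$, $d_n=1$, and $d_{m+1}=\eta_m^2$ for $m\geq n$. Suppose that $(C_m,F_m)$ is of level $m$ on the discs of radius $d_m$ centered on $S_m$. Let $h_m=h(C_m)$ and
\[
S_{m+1}=\{\zeta\in S_m:|h_m(\zeta)-c_k|\geq2\eta_m\text{ for }0<|k|\leq N_m\}.
\]
On a disc of radius $d_{m+1}$ centered on $S_{m+1}$, the function $h_m$ varies by at most $Kd_{m+1}/d_m\leq\eta_m$. So (NR) holds there and defines $(C_{m+1},F_{m+1})$. By item 1 of lemma \ref{lem step}, the definitions agree on overlapping discs.

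On these discs $|h_{m+1}-h_m|\leq K\e_m$. This difference is therefore Lipschitz on $S_{m+1}$ with constant $K\e_m/d_{m+1}=K\eta_m^3$: use Cauchy's estimate for points closer than $d_{m+1}/2$, and the uniform bound for the others. Summing over the steps, we get
\[
|h_m(\zeta)-h_m(\zeta')|\geq\tfrac14\delta_n^p|\zeta-\zeta'|\qquad\text{on }S_m.
\]
Each $k$ thus removes from $S_m$ a set of diameter at most $16\eta_m\delta_n^{-p}$. The total measure removed is at most
\[
K\delta_n^{-p}\sum_{m\geq n}N_m^d\eta_m\leq\delta_n^{p+2}\leq|J|/2.
\]

Let $\lambda$ correspond to a point of $\bigcap S_m$. By item 3 of lemma \ref{lem step}, $|F_m|_s=O(K_s^m)$ for every $s$, and then $|F_m|_0=O(N_m^{-\infty})$. By item 2, the successive conjugations are $1+O(N_m^{-\infty})$ in every $C^s$. Their product converges, so $\Conj_ZA_\lambda$ is constant for some $Z\in C^\infty(\T^d,GL(2,\C))$.

Apply $Z^{-1}$ to an eigenvector of this constant. We get a smooth map $\psi\neq0$ with $A_\lambda\psi=\mu\psi(\cdot+\a)$. Since $A_\lambda$ is unitary, $|\mu|=1$ and $|\psi|$ is constant. The $G$-valued map $B$ whose inverse has first column $\psi/|\psi|$ conjugates $A_\lambda$ to $\mathrm{diag}(\mu,\bar\mu)$.
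\end{proof}

\section{The abundance of reducible cocycles}

\subsection{Almost reducible cocycles}

\begin{proof}[Proof of corollary \ref{cor local}]
For $S\in G$, the cocycle $Se^{\lambda\ii}S^{-1}e^F$ is conjugate to $e^{\lambda\ii}e^{\Ad(S^{-1})F}$. Theorem \ref{thm local} applies to these families on $[0,2\pi]$, uniformly in $S$. Item 1 follows from Weyl's integration formula.

For item 2, fix a random series. Let $Q_*$ have no zero, and suppose that $A_*=Q_*/|Q_*|$ is almost reducible. Some conjugates of $A_*$ converge to a diagonal constant $C$. Let $\e$ be given by theorem \ref{thm local} for $C_\lambda=e^{\lambda\ii}C$, $I=[0,1]$ and $\Omega=\{|\lambda|<2\}$. Fix $B$ such that
\[
\sup_\Omega\|e^{\lambda\ii}\Conj_BA_*-C_\lambda\|_{s_0}<\e/2.
\]
Let $W_*=B(\cdot+\a)^{-1}\ii B(\cdot+\a)Q_*$. For $Q,W_1,W_2\in C^\infty(\T^d,\HH)$, put
\[
\Gamma(\lambda)=(\cos\lambda-1)W_1+(\sin\lambda)W_2,\qquad
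A_\lambda=\Conj_B\frac{Q+\Gamma(\lambda)}{\sqrt{\det(Q+\Gamma(\lambda))}}.
\]
For $(Q,W_1,W_2)=(Q_*,Q_*,W_*)$, the determinant equals $|Q_*|^2$ and $A_\lambda=e^{\lambda\ii}\Conj_BA_*$. For all nearby triples, $A_\lambda$ is thus well defined on $\Omega$ and satisfies the hypotheses of theorem \ref{thm local}.

Fix such $W_1,W_2$ in the span of the $V_j$, and a neighborhood $\mathcal W'$ of $Q_*$ in which $Q$ may vary. Since $\Gamma(0)=0$, there are a neighborhood $\mathcal W$ of $Q_*$ and an interval $J=[0,\lambda_1]\subset I$ with $\mathcal W-\Gamma(J)\subset\mathcal W'$. Let $\Sigma$ be the set of $Q\in\mathcal W$ for which $Q/|Q|$ is not reducible. Every curve $Q+\Gamma(J)$ that meets $\Sigma$ has $Q\in\mathcal W'$, so it meets $\Sigma$ for a null set of $\lambda$. By lemma \ref{lem fubini}, $\Sigma$ has probability zero. Countably many neighborhoods $\mathcal W$ cover all the possible $Q_*$.
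\end{proof}

\subsection{Cocycles of positive degree}

The obstruction in the next lemma is the one found in \cite{Kr01}.

\begin{lem}\label{lem unstable}
Let $\a\in\T$ be irrational and $A_*=e^{(2\pi rx+\theta)\ii}$, with $r\geq1$ an integer. There is a non-zero continuous $\R$-linear map $\ell:C^\infty(\T,\g)\to\C$ with the following property. If $A_\lambda$ is a smooth curve of cocycles with $A_0=A_*$ and $\ell(A_*^{-1}\partial_\lambda A_\lambda|_{\lambda=0})\neq0$, then $A_\lambda$ has degree less than $r$ for all small $\lambda\neq0$.
\end{lem}

\begin{proof}
Let $\xi:\T\to\C$ be the $\ii^\perp$ component of $A_*^{-1}\partial_\lambda A_\lambda|_{\lambda=0}$. Write $A_\lambda=e^{\Phi\ii}e^\beta$ with $\beta\perp\ii$, where
\[
\Phi=2\pi rx+\theta+O(\lambda),\qquad\beta=\lambda\xi+O(\lambda^2)\qquad\text{in }C^1.
\]
The degree is an upper semicontinuous integer, so it is at most $r$ for small $\lambda$. Suppose that it equals $r$ along a sequence of non-zero $\lambda\to0$. As $\Phi'\geq\pi r$, lemma \ref{lem identity} gives $X^2\leq K|\lambda|(X+|\lambda|)$. Thus $\|u-\ii\|=O(\lambda)$.

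Let $y$ be the $\ii^\perp$ component of $u$. The equation $u(\cdot+\a)=\Ad(A_\lambda)u$ gives
\[
y(\cdot+\a)=e^{2i\Phi}(y-2i\beta)+O(\lambda^2)\qquad\text{in }L^2.
\]
A weak limit point $y_0\in L^2$ of $y/\lambda$ therefore satisfies
\[
e_{k+2r}\,\hat y_0(k+2r)=e^{2i\theta}\big(\hat y_0(k)-2i\hat\xi(k)\big).
\]
Define unimodular numbers $\mu_k$, $k\in2r\Z$, by $\mu_0=1$ and $\mu_{k+2r}=\mu_ke_{k+2r}e^{-2i\theta}$. Multiply the relation by $\mu_ke^{-2i\theta}$ and sum. Since $\hat y_0(k)\to0$ at both ends, the sum telescopes to
\[
\sum_{k\in2r\Z}\mu_k\hat\xi(k)=0.
\]
The left side defines $\ell$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm main}, item 1]
By theorem \ref{thm class} and corollary \ref{cor local}, the non-reducible cocycles of degree zero form a negligible set. Fix an integer $r\geq1$ and a random series. It remains to show that the set $\Sigma$ of those $Q$ for which $Q/|Q|$ has degree $r$ has probability zero.

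Let $Q\in\Sigma$. Since $\a$ is Diophantine, the function $\varphi$ of theorem \ref{thm class} is smoothly cohomologous to a constant. So $\Conj_B(Q/|Q|)=A_*$ for some smooth $B$, with $A_*$ as in lemma \ref{lem unstable}. The continuous linear map
\[
V\longmapsto A_*^{-1}\,\partial_\lambda\big|_{\lambda=0}\Conj_B\frac{Q+\lambda V}{|Q+\lambda V|}
\]
is onto $C^\infty(\T,\g)$. Its composition with $\ell$ is therefore non-zero on some $V_j$.

It follows that $\Sigma=\bigcup_j\Sigma_j$, where $\Sigma_j$ consists of the $Q\in\Sigma$ such that $Q+\lambda V_j\notin\Sigma$ for all small $\lambda\neq0$. Every line in the direction $V_j$ meets $\Sigma_j$ in a countable set. We conclude by lemma \ref{lem fubini} with $\Gamma(\lambda)=\lambda V_j$.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor dense}]
We prove density by induction on the degree. If $r=0$, the estimates of theorem \ref{thm class} show that the reducible cocycles $\Conj_{B_q^{-1}}C_q$ converge to $A$ in $C^\infty$. If $r>0$, approximate $\varphi$ by trigonometric polynomials, which are cohomologous to constants. Then $A$ is a limit of conjugates of cocycles of the form $A_*$. By lemma \ref{lem unstable}, it is a limit of cocycles of smaller degree.

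For the second statement, suppose first that $r=0$. Dirichlet's theorem gives $1\leq n\leq q^4$ with $|||n\a|||\leq q^{-2}$ and $|C_q^n-\mathrm{Id}|\leq2\pi q^{-2}$. Then
\[
A_n=B_q(\cdot+n\a)^{-1}\big(C_q^n+O(q^{-\infty})\big)B_q=\mathrm{Id}+O(1/q),
\]
and the cocycle is rigid. If $r>0$, the function $(x,S)\mapsto\langle u(x),\Ad(S)\ii\rangle$ is smooth, invariant and non-constant.
\end{proof}

\subsection{Liouvillean rotations}

\begin{proof}[Proof of theorem \ref{thm main}, item 2]
Choose increasing denominators $q_j\geq2$ with $|||q_j\a|||\leq q_j^{-5j}$. Let $\phi$ be a smooth function supported in $(-1,1)$ with $\phi(0)=1$, and let $\phi_j$ be the periodization of $\phi(4q_jx)$. Take a compactly supported random series which contains the terms $q_j^{-j}\phi_jT_j$, with $T_j$ uniform in the unit cube of $\HH$. Let $Q_0$ be arbitrary, and put $A=Q/|Q|$.

Fix $j$ and write $q=q_j$. By \eqref{sep}, the points $k\a$, $0<k<q$, avoid the support of $\phi_j$. This support has length at most $1/2q$, so there is also $x_j$ such that the points $x_j+k\a$, $0\leq k<q$, avoid it. Hence $A_{q-1}(\a)$ and $A_q(x_j)$ do not depend on $T_j$.

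Consider the event that $|Q(0)|\leq M$ and that $\Conj_BA$ is a constant $C$ for some $B$ with $\|B\|_1\leq M$. On this event $|\tr A_q(x)-\tr C^q|\leq2M|||q\a|||$ for all $x$. In particular
\[
\big|\tr\big(A_{q-1}(\a)A(0)\big)-\tr A_q(x_j)\big|\leq4Mq^{-5j}.
\]
Condition on all the coefficients except $T_j$. The law of $A(0)$, restricted to $|Q(0)|\leq M$, has density at most $KM^4q^{4j}$ with respect to Haar measure. Under Haar measure the trace has bounded density. The event therefore has probability at most $KM^5q_j^{-j}$ for every $j$, hence zero. Taking the union over all integers $M$ finishes the proof.
\end{proof}

\end{document}
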